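\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\cL{\mathcal{L}}
\newcommand\frA{\mathfrak{A}}
\newcommand\WO{\mathring{W}}
\newcommand\cHO{\mathring{\mathcal{H}}}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Exact range of solvability]
{On the exact range of solvability for parabolic equations
in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cauchy problem for $u_{t}=a(t,x)u_{xx}+f$ is shown to be solvable
in $W^{1,2}_{p}$ for all $f\in L_{p}$ and all measurable $a$ with
$\kappa\leq a\leq\kappa^{-1}$ if and only if
$2/(1+\kappa)<p<2/(1-\kappa)$. Uniqueness holds for all such $a$ if
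and only if $p\geq2/(1+\kappa)$. We also obtain an a priori estimate
with the best constant, a weak type estimate at the upper endpoint, and
the exact range of $p$ in the Alexandrov estimate. The range of
solvability is the same for divergence type equations and for
multidimensional equations whose coefficients are measurable functions
of time and one space variable.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q=(0,1)\times\bR$ and $p\in(1,\infty)$. All functions below are
real valued, $D=\partial/\partial x$, and $\|\cdot\|_{p}$ is the norm
in $L_{p}(Q)$. The space $W^{1,2}_{p}(Q)$ consists of the functions
$u(t,x)$ with $u,u_{x},u_{xx},u_{t}\in L_{p}(Q)$, and
$\WO^{1,2}_{p}(Q)$ is its subspace defined by $u(0,\cdot)=0$. Put
$$
Mu=\max(|u_{t}|,|u_{xx}|),\quad p^{*}=\max(p,p/(p-1)).
$$
Then $\|Mu\|_{p}$ is an equivalent norm in $\WO^{1,2}_{p}(Q)$.

For $\kappa\in(0,1)$ let $\frA_{\kappa}$ be the set of Borel functions
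$a$ on $Q$ with $\kappa\leq a\leq\kappa^{-1}$, and let
$$
p_{-}=p_{-}(\kappa)=\frac{2}{1+\kappa},\quad
p_{+}=p_{+}(\kappa)=\frac{2}{1-\kappa}.
$$
These exponents are conjugate. We ask for which $p$ the equation
\begin{equation}\label{eq}
u_{t}=au_{xx}+f
\end{equation}
has a solution in $\WO^{1,2}_{p}(Q)$, and for which $p$ it has at most
one, no matter how $a\in\frA_{\kappa}$ and $f\in L_{p}(Q)$ are chosen.

It is classical that both properties hold for $p$ close to $2$. Krylov
\cite{Kr} showed that, for a suitable $\kappa$ depending on $p$,
uniqueness can fail if $p<3/2$ and existence can fail if $p>3$. His
$\kappa$ tends to zero as $p$ approaches $[3/2,3]$, and this interval
was left open. Dong and Li \cite{DL} recently showed that the a priori
estimate fails at $p=p_{\pm}$. They also proved unique solvability for
$|p-2|<c\kappa$, where $c$ is a small absolute constant, and left the
endpoints of the interval of solvability undetermined. Their examples
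do not give nonuniqueness.

We answer both questions completely. Existence holds exactly for
$p_{-}<p<p_{+}$, and uniqueness holds exactly for $p\geq p_{-}$. We
also find all exponents in the Alexandrov estimate, a problem discussed
in \cite{Kr} and \cite{DL}, and we treat the multidimensional equations
that motivated \cite{Kr}. The picture is the same as for the Beltrami
equation and for elliptic equations in the plane, see
\cite{As,AIS,PV,AFS}.

The positive results come from the inequality
\begin{equation}\label{heat}
\|u_{t}+u_{xx}\|_{p}\leq(p^{*}-1)\|u_{t}-u_{xx}\|_{p},
\quad u\in\WO^{1,2}_{p}(Q).
\end{equation}
Its elliptic prototype is Iwaniec's conjecture on the norm of the
Beurling--Ahlfors transform, which was recently proved in \cite{AAB}
(see also \cite{Gu}). Section \ref{sec aux} is a parabolic counterpart
of that result, and the tools used there are not new. The use of an
obstacle problem in place of the Calder\'on--Zygmund decomposition is
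taken from Ouyang, Spector, and Stockdale \cite{OSS} (see also
\cite{BS,CCLZ,BSD}). The passage from truncated quadratic functions to
Burkholder's function \cite{Bu} is taken from Baernstein and
Montgomery-Smith \cite{BM}. Our examples are built on staircase
laminates, as in \cite{Fa,AFS}, and we realize these by oscillations in
$x$ and in $t$, as in \cite{DL}. The staircase of \cite{DL} lies in the
region where $u_{t}u_{xx}>0$. Ours runs through the region where
$u_{t}u_{xx}<0$, so that the errors have to be removed by a further
iteration.

The results are stated in Section \ref{sec main}. Inequality
\eqref{heat} and a refinement of it are proved in Section \ref{sec aux}
and applied to \eqref{eq} in Section \ref{sec pos}. In Section
\ref{sec comp} we construct compactly supported solutions of the
homogeneous equation, from which all negative results are derived in
Section \ref{sec neg}. Sections \ref{sec div} and \ref{sec multi} are
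devoted to divergence type and multidimensional equations.

\section{Main results}\label{sec main}

A dilation of the $x$-axis reduces the case $0<\beta\leq a\leq\alpha$
to the case $a\in\frA_{\kappa}$ with $\kappa=\sqrt{\beta/\alpha}$, so
nothing is lost by our normalization. We fix $\kappa\in(0,1)$ and note
that $p_{-}<p<p_{+}$ is the same as $|1-2/p|<\kappa$.

\begin{theorem}\label{thm solv}
Let $p_{-}<p<p_{+}$. Then for any $a\in\frA_{\kappa}$ and
$f\in L_{p}(Q)$ equation \eqref{eq} has a unique solution
$u\in\WO^{1,2}_{p}(Q)$, and
\begin{equation}\label{est}
\|Mu\|_{p}\leq\frac{1+\kappa}{\kappa-|1-2/p|}\,
\Big\|\frac{f}{1+a}\Big\|_{p}.
\end{equation}
No smaller constant serves in \eqref{est} for all such $a$ and $f$.
\end{theorem}

In particular, $\|Mu\|_{p}\leq(\kappa-|1-2/p|)^{-1}\|f\|_{p}$. The next
theorem describes what survives at the endpoints.

\begin{theorem}\label{thm end}
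Let $a\in\frA_{\kappa}$.

(i) If $p\geq p_{-}$, then \eqref{eq} has at most one solution in
$\WO^{1,2}_{p}(Q)$.

(ii) If $f\in L_{2}(Q)\cap L_{\infty}(Q)$ and $u\in\WO^{1,2}_{2}(Q)$
solves \eqref{eq}, then for all $\lambda>0$
$$
\lambda^{p_{+}}|\{Mu>\lambda\}|\leq
N(\kappa)\|f\|_{\infty}^{p_{+}-2}\|f\|_{2}^{2}.
$$
\end{theorem}

In (ii) one cannot assert that $Mu\in L_{p_{+}}(Q)$. This is seen by
multiplying the solution from Theorem 2.2 of \cite{DL} by a cutoff
function.

\begin{theorem}\label{thm neg}
There is an $a\in\frA_{\kappa}$, taking only the values $\kappa$ and
$\kappa^{-1}$, with the following properties.

(i) Equation \eqref{eq} with $f\equiv0$ has infinitely many linearly
independent continuous solutions which have compact support in $Q$ and
belong to $\WO^{1,2}_{p}(Q)$ for all $p<p_{-}$. It also has an
unbounded solution belonging to $\WO^{1,2}_{p}(Q)$ for all
$p<\min(p_{-},3/2)$.

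(ii) If $p=p_{-}$ or $p\geq p_{+}$, then there is an $f\in L_{p}(Q)$
for which \eqref{eq} has no solution in $\WO^{1,2}_{p}(Q)$.
\end{theorem}

\begin{corollary}\label{cor}
Equation \eqref{eq} is solvable in $\WO^{1,2}_{p}(Q)$ for all
$a\in\frA_{\kappa}$ and $f\in L_{p}(Q)$ if and only if
$p_{-}<p<p_{+}$. Uniqueness in $\WO^{1,2}_{p}(Q)$ holds for all
$a\in\frA_{\kappa}$ if and only if $p\geq p_{-}$.
\end{corollary}

Only nonsolvability for $p<p_{-}$ needs a comment. Such a $p$ equals
$p_{-}(\kappa')$ for some $\kappa'\in(\kappa,1)$, and
$\frA_{\kappa'}\subset\frA_{\kappa}$, so Theorem \ref{thm neg} (ii)
applies with $\kappa'$ in place of $\kappa$.

\begin{remark}
Thus, for any $p\in(1,2)$, nonuniqueness occurs in the class
$1\leq a\leq\alpha$ if and only if $\alpha>p^{2}/(2-p)^{2}$. The single
value $\alpha=9$ serves the whole range $p<3/2$ considered in
\cite{Kr}. On the other hand, the solutions in \cite{Kr} are classical
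in $Q$, whereas ours satisfy the equation only almost everywhere.
Nonsolvability for $p\geq p_{+}$, with a coefficient that is not
two-valued, can also be deduced from \cite{DL}.
\end{remark}

\begin{theorem}\label{thm alex}
There is a constant $N$ such that
\begin{equation}\label{alex}
\sup_{Q}|u|\leq N\|u_{t}-au_{xx}\|_{p}
\end{equation}
for all $a\in\frA_{\kappa}$ and $u\in\WO^{1,2}_{p}(Q)$ if and only if
$p>\max(3/2,p_{-})$.
\end{theorem}

In \cite{DL} the corresponding estimate in a rectangle is proved for
$p>2-c\kappa$ and disproved for $p\leq p_{-}$. Theorem \ref{thm alex}
is a parabolic analogue of Pucci's conjecture, for which we refer to
\cite{CTW,HW}.

We pass to divergence type equations in the setting of \cite{Kr}. Let
$\Lambda=(1-D^{2})^{1/2}$ and
$\cHO^{1}_{p}(Q)=\Lambda\WO^{1,2}_{p}(Q)$. The equation
\begin{equation}\label{div}
u_{t}=(au_{x})_{x}+\Lambda f
\end{equation}
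is understood in the sense of distributions.

\begin{theorem}\label{thm div}
Equation \eqref{div} is solvable in $\cHO^{1}_{p}(Q)$ for all
$a\in\frA_{\kappa}$ and $f\in L_{p}(Q)$ if and only if
$p_{-}<p<p_{+}$. In that case
$\|u\|_{p}+\|u_{x}\|_{p}\leq N(\kappa,p)\|f\|_{p}$. Uniqueness in
$\cHO^{1}_{p}(Q)$ holds for all $a\in\frA_{\kappa}$ if and only if
$p\geq p_{-}$.
\end{theorem}

Finally, let $d\geq2$, $x=(x^{1},x')\in\bR^{d}$,
$Q^{d}=(0,1)\times\bR^{d}$, and
$$
\cL u=u_{t}-a^{ij}(t,x^{1})D_{ij}u,
$$
where $(a^{ij})$ is a Borel symmetric matrix with eigenvalues in
$[\delta,\delta^{-1}]$, $\delta\in(0,1)$. The space
$\WO^{1,2}_{p}(Q^{d})$ is defined in the same way as for $d=1$.

\begin{theorem}\label{thm multi}
Let $a^{11}\in\frA_{\kappa}$ and $p_{-}<p<p_{+}$. Then for any
$f\in L_{p}(Q^{d})$ the equation $\cL u=f$ has a unique solution
$u\in\WO^{1,2}_{p}(Q^{d})$, and
\begin{equation}\label{multi}
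\|u\|_{W^{1,2}_{p}(Q^{d})}\leq
N(d,\delta,\kappa,p)\|\cL u\|_{L_{p}(Q^{d})}.
\end{equation}
\end{theorem}

\begin{remark}
This range depends only on the bounds for $a^{11}$, and it cannot be
enlarged. Indeed, take the matrix $\operatorname{diag}(a,1,\dots,1)$,
apply \eqref{multi} to $u(t,x^{1})\zeta(\varepsilon x')$ with
$\zeta\in C^{\infty}_{0}$, and let $\varepsilon\downarrow0$. The result
is an a priori estimate for \eqref{eq} which is uniform in
$a\in\frA_{\kappa}$. By the method of continuity and Corollary
\ref{cor} it forces $p_{-}<p<p_{+}$.
\end{remark}

\section{Auxiliary results}\label{sec aux}

In this section and the next one we associate with a function $u$ the
functions
$$
g=u_{t}-u_{xx},\quad h=u_{t}+u_{xx},\quad\text{so that}\quad
|g|+|h|=2Mu.
$$
The map $u\mapsto g$ is an isomorphism of $\WO^{1,2}_{p}(Q)$ onto
$L_{p}(Q)$ for all $p\in(1,\infty)$, see \cite{LSU}. We denote its
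inverse by $G$ and put $S=I+2D^{2}G$. Then $h=Sg$. For
$u\in\WO^{1,2}_{2}(Q)$ integration by parts gives
\begin{equation}\label{energy}
\int_{Q}(g^{2}-h^{2})\,dxdt=2\int_{\bR}u_{x}^{2}(1,x)\,dx.
\end{equation}

\begin{lemma}\label{lem obst}
Let $g\in L_{2}(Q)$ and $\lambda>0$. Then there are
$w\in\WO^{1,2}_{2}(Q)$ and $\sigma\in L_{2}(Q)$ such that, almost
everywhere,
$$
w_{t}-w_{xx}+\lambda\sigma=g,\quad|\sigma|\leq1,\quad
\sigma=\sign w\quad\text{on}\quad E:=\{w\ne0\}.
$$
Moreover, $|E|<\infty$ and
\begin{equation}\label{mass}
\lambda|E|+\int_{\bR}|w(1,x)|\,dx\leq\int_{E}|g|\,dxdt.
\end{equation}
\end{lemma}

\begin{proof}
Let $\beta_{n}(s)=\tanh ns$ and
$B_{n}(s)=\int_{0}^{s}\beta_{n}(r)\,dr$, so that
$0\leq B_{n}(s)\uparrow|s|$. Since $\beta_{n}'\geq0$, integration by
parts shows that for any $w\in\WO^{1,2}_{2}(Q)$
\begin{equation}\label{kato}
\int_{Q}(w_{t}-w_{xx})\beta_{n}(w)\,dxdt
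\geq\int_{\bR}B_{n}(w(1,x))\,dx\geq0.
\end{equation}

The function $\beta_{n}$ is Lipschitz continuous and $\beta_{n}(0)=0$.
Hence the equation $w^{n}=G(g-\lambda\beta_{n}(w^{n}))$ can be solved
by successive approximations in $C([0,1],L_{2}(\bR))$, and
$w^{n}\in\WO^{1,2}_{2}(Q)$. By \eqref{kato} we have
$\lambda\|\beta_{n}(w^{n})\|_{2}\leq\|g\|_{2}$, so that the $w^{n}$ are
bounded in $\WO^{1,2}_{2}(Q)$. Along a subsequence, $w^{n}\to w$ weakly
in this space and almost everywhere, and $\beta_{n}(w^{n})\to\sigma$
weakly in $L_{2}(Q)$. On $E$ we have $\beta_{n}(w^{n})\to\sign w$
almost everywhere. This gives the first assertion and shows that
$|E|\leq\|\sigma\|_{2}^{2}<\infty$.

Now apply \eqref{kato} to the limit function $w$ and let $n\to\infty$.
The integrand on the left vanishes outside the set $E$ of finite
measure. By dominated and monotone convergence
$$
\int_{E}(g-\lambda\sign w)\sign w\,dxdt\geq\int_{\bR}|w(1,x)|\,dx,
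$$
which implies \eqref{mass}.
\end{proof}

For $r,s\geq0$ and $\lambda>0$ define, following \cite{BM},
$$
\Phi_{\lambda}(r,s)=
\begin{cases}
r^{2}-s^{2}&\text{if}\quad r+s\leq\lambda,\\
2\lambda r-\lambda^{2}&\text{if}\quad r+s>\lambda.
\end{cases}
$$
The first expression minus the second one equals
$(\lambda-r)^{2}-s^{2}$. Therefore $\Phi_{\lambda}$ is continuous and
\begin{equation}\label{two}
\Phi_{\lambda}(r,s)\geq2\lambda r-\lambda^{2}\quad\text{always},\qquad
\Phi_{\lambda}(r,s)\geq r^{2}-s^{2}\quad\text{if}\quad r\leq\lambda.
\end{equation}
Also,
\begin{equation}\label{size}
|\Phi_{\lambda}(r,s)|\leq\min\big((r+s)^{2},2\lambda(r+s)\big).
\end{equation}

Take any $\zeta\in C^{\infty}_{0}(\bR)$ with
$\|\zeta\|_{L_{2}(\bR)}\leq1$ and $|\zeta'|\leq1$, and set
$$
m(u)=\Big|\int_{\bR}u(1,x)\zeta'(x)\,dx\Big|.
$$
This quantity is only needed for uniqueness at $p=p_{-}$.

\begin{lemma}\label{lem level}
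For any $u\in\WO^{1,2}_{2}(Q)$ and $\lambda>0$
$$
\int_{Q}\Phi_{\lambda}(|g|,|h|)\,dxdt\geq
\min\big(m^{2}(u)/2,\lambda m(u)\big)\geq0.
$$
\end{lemma}

\begin{proof}
Take $w,\sigma,E$ from Lemma \ref{lem obst} and put
$$
v=u-w,\quad A=\|v_{x}(1,\cdot)\|_{L_{2}(\bR)},\quad
B=\|w(1,\cdot)\|_{L_{1}(\bR)}.
$$
Then $v_{t}-v_{xx}=\lambda\sigma$. The derivatives of a Sobolev
function vanish almost everywhere on its zero set. Applying this to $w$
and then to $w_{x}(t,\cdot)$ we get $w_{t}=w_{xx}=0$ almost everywhere
in $Q\setminus E$. Hence on this set $g=\lambda\sigma$,
$|g|\leq\lambda$, and $h=v_{t}+v_{xx}$. By \eqref{two} and by
\eqref{energy} applied to $v$,
$$
\int_{Q\setminus E}\Phi_{\lambda}(|g|,|h|)\,dxdt\geq
\int_{Q\setminus E}\big(\lambda^{2}\sigma^{2}-(v_{t}+v_{xx})^{2}\big)
\,dxdt\geq2A^{2}-\lambda^{2}|E|.
$$
By \eqref{two} and \eqref{mass},
$$
\int_{E}\Phi_{\lambda}(|g|,|h|)\,dxdt\geq
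2\lambda\int_{E}|g|\,dxdt-\lambda^{2}|E|\geq\lambda^{2}|E|+2\lambda B.
$$
The sum of the two integrals is thus at least $2A^{2}+2\lambda B$.
Since $m(u)\leq A+B$, one of $A$, $B$ is at least $m(u)/2$, and the
assertion follows.
\end{proof}

\begin{lemma}\label{lem burk}
Let $p\in(1,2)$. There is a constant $\nu=\nu(p)>0$ such that for any
$u\in\WO^{1,2}_{p}(Q)$
\begin{equation}\label{burk}
\int_{Q}\big(|g|-(p-1)|h|\big)(|g|+|h|)^{p-1}\,dxdt\geq\nu\,m^{p}(u).
\end{equation}
\end{lemma}

\begin{proof}
Both sides are continuous on $\WO^{1,2}_{p}(Q)$, so we may assume that
$u$ also belongs to $\WO^{1,2}_{2}(Q)$. With $\rho=r+s$ we have
\begin{align*}
\int_{0}^{\infty}\lambda^{p-3}\Phi_{\lambda}(r,s)\,d\lambda
&=\frac{2r\rho^{p-1}}{p-1}-\frac{\rho^{p}}{p}
+\frac{(r-s)\rho^{p-1}}{2-p}\\
&=\frac{2\,(r-(p-1)s)\rho^{p-1}}{p(p-1)(2-p)}.
\end{align*}
By \eqref{size} the integral of the absolute value is at most
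$N(p)\rho^{p}$. It remains to multiply the inequality of Lemma
\ref{lem level} by $\lambda^{p-3}$, integrate over $(0,\infty)$, and
use Fubini's theorem.
\end{proof}

\begin{lemma}\label{lem heat}
For any $p\in(1,\infty)$ the norm of $S$ in $L_{p}(Q)$ is at most
$p^{*}-1$, that is, \eqref{heat} holds.
\end{lemma}

\begin{proof}
For $p=2$ use \eqref{energy}. For $p<2$ we have $p^{*}-1=1/(p-1)$, and
the result follows from \eqref{burk} and Burkholder's inequality
\cite{Bu}
$$
r^{p}-(p-1)^{p}s^{p}\geq c\,(r-(p-1)s)(r+s)^{p-1},\quad
c=p^{2-p}(p-1)^{p-1}.
$$
To verify the latter, let $s=1-r$ and denote by $\phi(r)$ the
difference of its two sides. Both $\phi$ and $\phi'$ vanish at
$r_{0}=1-1/p$, while $\phi''$ is decreasing and $\phi''(r_{0})>0$.
Hence, for some $r_{1}>r_{0}$, the function $\phi$ is convex and
nonnegative on $[0,r_{1}]$ and concave on $[r_{1},1]$. Finally,
$\phi(1)=1-c\geq0$, because $c\leq(2-p)p+(p-1)^{2}=1$ by the inequality
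between the geometric and arithmetic means.

Since $Gg(t)=\int_{0}^{t}e^{(t-s)D^{2}}g(s)\,ds$, the adjoint of $S$ is
$JSJ$, where $Jg(t,x)=g(1-t,x)$. This settles the case $p>2$.
\end{proof}

\section{Proof of Theorems \ref{thm solv} and \ref{thm end}}
\label{sec pos}

Let $a\in\frA_{\kappa}$ and put
$$
\mu=\frac{a-1}{a+1},\quad k=\frac{1-\kappa}{1+\kappa}.
$$
Then $|\mu|\leq k$, $p_{-}=1+k$, and $p_{+}=1+1/k$. Since $2u_{t}=h+g$
and $2u_{xx}=h-g$, a function $u\in\WO^{1,2}_{p}(Q)$ satisfies
\eqref{eq} if and only if
\begin{equation}\label{belt}
(I-\mu S)g=\frac{2f}{1+a}.
\end{equation}
In that case
\begin{equation}\label{point}
(1+\kappa)|g|\leq(1-\kappa)|h|+2|f|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm solv}]
The condition $p_{-}<p<p_{+}$ means that $k(p^{*}-1)<1$. By Lemma
\ref{lem heat} the operator $\mu S$ is then a strict contraction in
$L_{p}(Q)$. Hence \eqref{belt} has a unique solution, and
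$$
\|Mu\|_{p}\leq\frac{\|g\|_{p}+\|h\|_{p}}{2}\leq\frac{p^{*}}{2}\|g\|_{p}
\leq\frac{p^{*}}{1-k(p^{*}-1)}\Big\|\frac{f}{1+a}\Big\|_{p}.
$$
This is \eqref{est}, because $1-2/p^{*}=|1-2/p|$. The optimality of the
constant is proved in Section \ref{sec neg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm end}]
(i) Let $p=p_{-}$ and let $u\in\WO^{1,2}_{p}(Q)$ satisfy
$u_{t}=au_{xx}$. By \eqref{point} we have $|g|\leq(p-1)|h|$, so
\eqref{burk} gives $m(u)=0$ for every admissible $\zeta$. Thus
$u(1,\cdot)$ is constant and, being in $L_{p}(\bR)$, it is zero. The
same argument applies to $u(\tau t,\sqrt{\tau}x)$ for any
$\tau\in(0,1)$. Hence $u=0$.

The case $p_{-}<p\leq2$ is covered by Theorem \ref{thm solv}. Let $p>2$
and let $u\in\WO^{1,2}_{p}(Q)$ solve \eqref{eq}. For $y\in\bR$ and
$\varepsilon\in(0,1)$ set $\eta(x)=1/\cosh(\varepsilon(x-y))$. Then
$v=\eta u\in\WO^{1,2}_{2}(Q)$ and
$$
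|v_{t}-av_{xx}|\leq\eta|f|+2\varepsilon\kappa^{-1}(|v_{x}|+|v|).
$$
We use \eqref{est} with exponent $2$, fix $\varepsilon$ small depending
only on $\kappa$, and obtain
\begin{equation}\label{weight}
\|\eta u\|_{W^{1,2}_{2}(Q)}\leq N(\kappa)\|\eta f\|_{2}
\leq N(\kappa,p)\|f\|_{p}.
\end{equation}
In particular, $u=0$ if $f=0$.

(ii) Write $p=p_{+}$ and $b=\|f\|_{\infty}$. Continue $u$ to
$\Pi=(0,\infty)\times\bR$ by $u(t)=e^{(t-1)D^{2}}u(1)$ for $t>1$, and
put $a=1$, $f=0$ there. Then \eqref{point} holds in $\Pi$, and $u(t)$
is bounded in $L_{2}(\bR)$. Also
$\|h\|_{L_{2}(\Pi)}\leq\|g\|_{2}\leq N(\kappa)\|f\|_{2}$ by
\eqref{energy} on long time intervals and by \eqref{est}.

Let $g^{\tau},h^{\tau}$ correspond to $u^{\tau}=(1-t/\tau)_{+}u$. They
converge to $g,h$ in $L_{2}(\Pi)$ as $\tau\to\infty$. The function
$\tau^{-1}u^{\tau}(\tau(1-t),\sqrt{\tau}x)$ belongs to
$\WO^{1,2}_{2}(Q)$ and vanishes for $t=1$. Reversal of time
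interchanges $|g|$ and $|h|$. Therefore Lemma \ref{lem level} and
\eqref{energy} yield
$$
\int_{\Pi}\big(\Phi_{\lambda}(|h^{\tau}|,|g^{\tau}|)
-|h^{\tau}|^{2}+|g^{\tau}|^{2}\big)\,dxdt\geq0.
$$
Owing to \eqref{size} we can let $\tau\to\infty$. Since
$$
\Phi_{\lambda}(s,r)-s^{2}+r^{2}=(r+s-\lambda)_{+}(\lambda+r-s),
$$
and since $|g|-|h|\leq2b-\kappa\rho$ by \eqref{point}, where
$\rho=|g|+|h|$, we arrive at
$$
\int_{\Pi}(\rho-\lambda)_{+}(\lambda+2b-\kappa\rho)\,dxdt\geq0.
$$
In terms of $H(\lambda)=\int_{\Pi}(\rho-\lambda)_{+}^{2}\,dxdt$ this
reads
$$
(p-2)H(\lambda)+(\lambda+pb)H'(\lambda)\leq0,\quad\lambda>0.
$$
Hence $(\lambda+pb)^{p-2}H(\lambda)$ does not increase, and
$$
\lambda^{p}|\{\rho>2\lambda\}|\leq\lambda^{p-2}H(\lambda)
\leq(pb)^{p-2}H(0)\leq N(\kappa)b^{p-2}\|f\|_{2}^{2}.
$$
It remains to recall that $\rho=2Mu$.
\end{proof}

\section{Solutions with compact support}\label{sec comp}

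We write $Pu=(u_{t},u_{xx})$. For $\xi=(A,B)\in\bR^{2}$ and $p\in(1,2)$
let
$$
F_{p}(\xi)=|A-\kappa B|\,|B-\kappa A|\,|\xi|^{p-2},\quad F_{p}(0)=0.
$$
This function is continuous, and its zero set $K_{\kappa}$ is the union
of the lines $A=\kappa B$ and $B=\kappa A$. Our aim is to find a
nonzero $u$ with compact support such that $Pu\in K_{\kappa}$ almost
everywhere. All rectangles below are open, bounded, and have sides
parallel to the axes.

To \emph{split} a point mass $c\delta_{\xi}$ means to replace it with
$c\theta\delta_{\xi'}+c(1-\theta)\delta_{\xi''}$, where
$\theta\in[0,1]$, $\xi=\theta\xi'+(1-\theta)\xi''$, and $\xi'-\xi''$ is
parallel to a coordinate axis. A \emph{laminate with center} $\xi$ is a
measure obtained from $\delta_{\xi}$ by finitely many splittings. The
following lemma is a variant of Lemma 4.1 of \cite{DL}.

\begin{lemma}\label{lem real}
Let $\pi$ be a laminate with center $\xi$ and let $R$ be a rectangle.
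Then there are $\varphi_{n}\in C^{\infty}_{0}(R)$ tending to zero
uniformly such that for every continuous $F$ on $\bR^{2}$
$$
\frac{1}{|R|}\int_{R}F(\xi+P\varphi_{n})\,dxdt\to\int F\,d\pi.
$$
\end{lemma}

\begin{proof}
Let $\pi=\sum\theta_{i}\delta_{\xi_{i}}$, where the points may repeat.
It suffices to find, for each $\varepsilon>0$, a function
$\varphi\in C^{\infty}_{0}(R)$ and disjoint sets $E_{i}\subset R$, each
a finite union of disjoint rectangles, such that
$$
|\varphi|\leq\varepsilon,\quad|P\varphi|\leq N,\quad
\xi+P\varphi=\xi_{i}\ \text{ on }E_{i},\quad
|E_{i}|\geq(1-\varepsilon)\theta_{i}|R|,
$$
with $N$ independent of $\varepsilon$ and $R$.

Consider first one splitting, $\xi'=\xi+b'e$, $\xi''=\xi+b''e$, where
$e$ is a coordinate vector. The $1$-periodic function equal to $b'$ on
$(0,\theta)$ and to $b''$ on $(\theta,1)$ has mean zero. Let $\omega$
be its mollification with a small radius. Let
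$\chi\in C^{\infty}_{0}(R)$, $0\leq\chi\leq1$, equal one on a rectangle
$R'$ that nearly fills $R$. Put
\begin{align*}
\varphi&=n^{-1}\chi\,\psi(nt),\quad\psi'=\omega,&&\text{if }e=(1,0),\\
\varphi&=n^{-2}\chi\,\psi(nx),\quad\psi''=\omega,&&\text{if }e=(0,1),
\end{align*}
where $\psi$ is periodic. On $R'$ the vector $P\varphi$ equals
$\omega(nt)e$ or $\omega(nx)e$, respectively, and everywhere
$|P\varphi|\leq\max(|b'|,|b''|)+O(1/n)$. So a large $n$ gives what is
required.

The general case follows by induction on the number of splittings. To
split $\theta_{i}\delta_{\xi_{i}}$, carry out the above construction in
each rectangle of $E_{i}$ and add the resulting functions to $\varphi$.
\end{proof}

\begin{lemma}\label{lem stair}
For any $\xi\in\bR^{2}$ there are laminates $\pi^{\xi}_{n}$ with center
$\xi$ such that for all $p\in(1,p_{-})$
$$
\lim_{n\to\infty}\int F_{p}\,d\pi^{\xi}_{n}=0,\quad
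\int|\eta-\xi|^{p}\,\pi^{\xi}_{n}(d\eta)\leq N_{p}F_{p}(\xi).
$$
Here $N_{p}=N(1-\kappa)^{-2}(p_{-}-p)^{-1}$ with an absolute constant
$N\geq1$.
\end{lemma}

\begin{proof}
Let $\pi_{1}=\delta_{(1,-1)}$. To obtain $\pi_{j+1}$ from $\pi_{j}$,
split the mass at $(j,-j)$ between $(j,\kappa j)\in K_{\kappa}$ and
$(j,-j-1)$. Then split the mass at the latter point between
$(-\kappa(j+1),-j-1)\in K_{\kappa}$ and $(j+1,-j-1)$. The only atom of
$\pi_{j}$ outside $K_{\kappa}$ is $(j,-j)$. Its mass $m_{j}$ satisfies
\begin{align*}
\frac{m_{j+1}}{m_{j}}
&=\frac{(1+\kappa)j}{(1+\kappa)j+1}\cdot
\frac{(1+\kappa)j+\kappa}{(1+\kappa)(j+1)}\\
&=\Big(1-\frac{1}{j+1}\Big)\Big(1-\frac{1-\kappa}{(1+\kappa)j+1}\Big).
\end{align*}
This ratio lies between $1-2/(j+1)$ and $\exp(-p_{-}/(j+1))$. It
follows that
$$
m_{j}\leq4(j+1)^{-p_{-}},\quad m_{j}-m_{j+1}\leq8(j+1)^{-p_{-}-1}.
$$
The mass $m_{j}-m_{j+1}$ is left at points of norm at most
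$\sqrt{2}(j+1)$. Hence
\begin{equation}\label{moment}
\int|\eta|^{p}\,\pi_{n}(d\eta)\leq\frac{24}{p_{-}-p},\quad
\int F_{p}\,d\pi_{n}=m_{n}n^{p}F_{p}(1,-1)\to0.
\end{equation}

Now take any $\xi=(A,B)$. If $\xi\in K_{\kappa}$, let
$\pi^{\xi}_{n}=\delta_{\xi}$. Otherwise, using the symmetries
$\xi\mapsto-\xi$ and $(A,B)\mapsto(B,A)$, we may assume that
$|B|\leq A$. Split $\delta_{\xi}$ between $\xi'=(A,\kappa A)$ and
$\xi''$, where $\xi''=(A,A/\kappa)\in K_{\kappa}$ if $B>\kappa A$ and
$\xi''=(A,-A)$ if $B<\kappa A$. In the second case also replace
$\delta_{\xi''}$ with the image of $\pi_{n}$ under $\eta\mapsto A\eta$.
This defines $\pi^{\xi}_{n}$, and the first assertion follows from
\eqref{moment}.

The mass given to $\xi''$ is at most $|B-\kappa A|/((1-\kappa)A)$.
Therefore, with an absolute constant $N$,
$$
\int|\eta-\xi|^{p}\,\pi^{\xi}_{n}(d\eta)\leq|B-\kappa A|^{p}
+\frac{N|B-\kappa A|A^{p-1}}{(1-\kappa)(p_{-}-p)}.
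$$
Since $|B-\kappa A|\leq2A$ and
$2F_{p}(\xi)\geq(1-\kappa)|B-\kappa A|A^{p-1}$, this gives the second
assertion.
\end{proof}

From now on $R=(1/8,1/4)\times(0,1)$.

\begin{lemma}\label{lem step}
Let $p,q\in(1,p_{-})$, $u\in C^{\infty}_{0}(R)$, and $\varepsilon>0$.
Then there is a $\varphi\in C^{\infty}_{0}(R)$ such that
$|\varphi|\leq\varepsilon$ and
$$
\int_{R}F_{q}(Pu+P\varphi)\,dxdt\leq\varepsilon,\quad
\|P\varphi\|_{p}^{p}\leq N_{p}\int_{R}F_{p}(Pu)\,dxdt+\varepsilon.
$$
\end{lemma}

\begin{proof}
Let $\gamma\in(0,1)$. Below $N$ denotes constants independent of
$\gamma$. Divide $R$, up to a null set, into finitely many rectangles
$R_{i}$ on which the oscillation of $Pu$ is at most $\gamma$. Let
$\xi_{i}$ be the value of $Pu$ at a minimum point of $F_{p}(Pu)$ in
$\bar R_{i}$. By Lemma \ref{lem stair} the $q$th moments of
$\pi^{\xi}_{n}$ are bounded uniformly in $n$ and in
$|\xi|\leq\max|Pu|$. Hence Lemmas \ref{lem stair} and \ref{lem real}
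provide $\varphi_{i}\in C^{\infty}_{0}(R_{i})$ with
$|\varphi_{i}|\leq\varepsilon$ for which the averages over $R_{i}$ of
$$
F_{q}(\xi_{i}+P\varphi_{i}),\quad|\xi_{i}+P\varphi_{i}|^{q},\quad
|P\varphi_{i}|^{p}
$$
do not exceed $\gamma$, $N$, and $N_{p}F_{p}(\xi_{i})+\gamma$,
respectively.

The function $F_{q}$ is homogeneous of degree $q$ and Lipschitz
continuous on the unit circle. Thus
$F_{q}(\eta+e)\leq F_{q}(\eta)+N\gamma(1+|\eta|^{q})$ if
$|e|\leq\gamma$. For $\varphi=\sum\varphi_{i}$ we get
$$
\int_{R}F_{q}(Pu+P\varphi)\,dxdt\leq N\gamma,\quad
\|P\varphi\|_{p}^{p}\leq N_{p}\int_{R}F_{p}(Pu)\,dxdt+\gamma,
$$
and it suffices to take $\gamma$ small.
\end{proof}

\begin{theorem}\label{thm comp}
Let $p_{0}\in(1,p_{-})$. There is a continuous function $u$, vanishing
outside $R$ and belonging to $\WO^{1,2}_{p}(Q)$ for all $p<p_{-}$, such
that $Pu\in K_{\kappa}$ almost everywhere and
$$
\max u\geq1,\quad
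\|Pu\|_{p_{0}}^{p_{0}}\leq\frac{N}{(1-\kappa)^{2}(p_{-}-p_{0})},
$$
where $N$ is an absolute constant.
\end{theorem}

\begin{proof}
Fix once and for all $u_{0}\in C^{\infty}_{0}(R)$ with $\max u_{0}=2$.
Take $p_{0}<p_{1}<\dots$ tending to $p_{-}$ and put
$\varepsilon_{j}=4^{-j-1}/N_{p_{j+1}}$. Define
$u_{j+1}=u_{j}+\varphi_{j}$, where $\varphi_{j}$ is given by Lemma
\ref{lem step} with $p_{j},p_{j+1},u_{j},\varepsilon_{j}$ in place of
$p,q,u,\varepsilon$. Then
$\|P\varphi_{0}\|_{p_{0}}^{p_{0}}\leq NN_{p_{0}}$, and for $j\geq1$
$$
\|P\varphi_{j}\|_{p_{j}}^{p_{j}}\leq
N_{p_{j}}\varepsilon_{j-1}+\varepsilon_{j}\leq2\cdot4^{-j}.
$$
Since $p_{j}<2$ and $|R|<1$, we have
$\|P\varphi_{j}\|_{p}\leq2^{1-j}$ for $p\leq p_{j}$, $j\geq1$. Also
$\sum\varepsilon_{j}<1$. Hence the $u_{j}$ converge, uniformly and in
$\WO^{1,2}_{p}(Q)$ for all $p<p_{-}$, to a function $u$ satisfying both
inequalities of the theorem.

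Along a subsequence $Pu_{j}\to Pu$ almost everywhere, and by Fatou's
lemma
$$
\int_{R}F_{p_{-}}(Pu)\,dxdt\leq
\lim_{j\to\infty}\int_{R}F_{p_{j}}(Pu_{j})\,dxdt=0.
$$
So $Pu\in K_{\kappa}$ almost everywhere.
\end{proof}

\section{Proof of Theorems \ref{thm neg} and \ref{thm alex}}
\label{sec neg}

\begin{proof}[Proof of Theorem \ref{thm neg}]
Take $u$ from Theorem \ref{thm comp} with any $p_{0}$, and fix Borel
versions of its derivatives. Put $a_{0}=\kappa$ where
$u_{t}=\kappa u_{xx}$ and $a_{0}=\kappa^{-1}$ elsewhere. Then
$u_{t}=a_{0}u_{xx}$. For $j=0,1,\dots$ the functions
$u^{j}(t,x)=u(4^{j}t,2^{j}x)$ are supported in the disjoint strips
$1/8\leq4^{j}t\leq1/4$. Let $a(t,x)=a_{0}(4^{j}t,2^{j}x)$ in the $j$th
strip and $a=\kappa$ in the rest of $(0,1/2]\times\bR$. Extend $a$ to
$Q$ by $a(t,x)=a(1-t,x)$.

Each $u^{j}$ satisfies the homogeneous equation, and
$\|Pu^{j}\|_{p}=2^{j(2-3/p)}\|Pu\|_{p}$. If $p<\min(p_{-},3/2)$, the
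series $\sum ju^{j}$ therefore converges in $\WO^{1,2}_{p}(Q)$ to an
unbounded solution. This proves (i).

For $p>p_{+}$ we argue by duality, as in \cite{Kr}. The function
$\Psi(t,x)=u(1-t,x)$ has compact support in $Q$, belongs to
$W^{1,2}_{p/(p-1)}(Q)$, and satisfies $\Psi_{t}=-a\Psi_{xx}$. If
$v\in W^{1,2}_{p}(Q)$ and $v_{t}=av_{xx}+f$, then
$$
\int_{Q}f\Psi_{xx}\,dxdt
=\int_{Q}(v_{t}\Psi_{xx}+v_{xx}\Psi_{t})\,dxdt=0.
$$
The last equality is checked by mollifying $\Psi$ and integrating by
parts. Since $\Psi_{xx}\not\equiv0$, there is an
$f\in C^{\infty}_{0}(Q)$ for which no solution exists.

By \eqref{belt}, the operator $I-\mu S$ in $L_{p}(Q)$ is thus not
injective for $p<p_{-}$ and not surjective for $p>p_{+}$. According to
\v Sne\u\i berg's theorem \cite{Sn}, if a linear operator is bounded in
$L_{p}$ for all $p\in(1,\infty)$, then the set of $p$ for which it is
invertible is open. Hence $I-\mu S$ is not invertible for $p=p_{\pm}$.
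For these $p$ it is injective by Theorem \ref{thm end} (i), so it is
not surjective. This proves (ii).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm solv}]
If $p=2$, the optimality of the constant is seen by taking
$a\equiv\kappa$ and $u=\varphi(t,nx)$ with a nonzero
$\varphi\in C^{\infty}_{0}(Q)$ and $n\to\infty$.

Let $p\ne2$, so that $\kappa':=|1-2/p|\in(0,\kappa)$. Suppose that
\eqref{est} holds with a constant less than
$(1+\kappa)/(\kappa-\kappa')$. For $b\in\frA_{\kappa'}$ put
$a=\min(\max(b,\kappa),\kappa^{-1})$. Then for any
$u\in\WO^{1,2}_{p}(Q)$
$$
\frac{|u_{t}-au_{xx}|}{1+a}\leq
\frac{\kappa-\kappa'}{1+\kappa}Mu+|u_{t}-bu_{xx}|.
$$
This is clear where $b\leq\kappa^{-1}$. Where $b>\kappa^{-1}$, the
left-hand side equals $|\kappa u_{t}-u_{xx}|/(1+\kappa)$, and we write
$$
\kappa u_{t}-u_{xx}=(\kappa-b^{-1})u_{t}+b^{-1}(u_{t}-bu_{xx}).
$$
It follows that $\|Mu\|_{p}\leq N\|u_{t}-bu_{xx}\|_{p}$ with $N$
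independent of $u$ and $b$. By the method of continuity the equation
$u_{t}=bu_{xx}+f$ is then solvable for all $b\in\frA_{\kappa'}$ and
$f\in L_{p}(Q)$. This contradicts Theorem \ref{thm neg} (ii), since $p$
is one of $p_{\pm}(\kappa')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm alex}]
Recall that $\WO^{1,2}_{p}(Q)$ is embedded in the space of bounded
continuous functions if $p>3/2$ (see \cite{LSU}) and contains unbounded
functions if $p\leq3/2$. So \eqref{alex} follows from \eqref{est} if
$\max(3/2,p_{-})<p\leq2$. If $p>2$, it follows from \eqref{weight},
since $\eta(y)=1$ and $y$ is arbitrary. Estimate \eqref{alex} is false
for $p\leq3/2$, and by Theorem \ref{thm neg} (i) it is false for
$p<p_{-}$.

It remains to consider $p=p_{-}(\kappa)$. Let $\kappa'\in(0,\kappa)$,
so that $p_{-}(\kappa')-p\geq(\kappa-\kappa')/2$. Take $u$ from Theorem
\ref{thm comp} with $\kappa'$ in place of $\kappa$ and with $p_{0}=p$.
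Put $a=\kappa$ where $u_{t}=\kappa'u_{xx}$ and $a=\kappa^{-1}$
elsewhere. Then $|u_{t}-au_{xx}|\leq\kappa^{-1}(\kappa-\kappa')|Pu|$,
and
$$
\max u\geq1,\quad
\|u_{t}-au_{xx}\|_{p}^{p}\leq N(\kappa)(\kappa-\kappa')^{p-1}.
$$
Letting $\kappa'\uparrow\kappa$ we see that \eqref{alex} fails.
\end{proof}

\section{Proof of Theorem \ref{thm div}}\label{sec div}

Fix $a$ and $p$. If $u\in\cHO^{1}_{p}(Q)$, then $u,u_{x}\in L_{p}(Q)$.
Since $\Lambda^{-1}D$ is bounded in $L_{p}(\bR)$, we also have
$v_{x}\in\cHO^{1}_{p}(Q)$ for any $v\in\WO^{1,2}_{p}(Q)$.

Let $F\in L_{p}(Q)$. The map $v\mapsto u=v_{x}$ is a bijection between
the solutions $v\in\WO^{1,2}_{p}(Q)$ of $v_{t}=av_{xx}+F$ and the
solutions $u\in\cHO^{1}_{p}(Q)$ of
\begin{equation}\label{div2}
u_{t}=(au_{x}+F)_{x}.
\end{equation}
Indeed, the inverse map is given by $v(t)=\int_{0}^{t}(au_{x}+F)\,ds$.
For this $v$, equation \eqref{div2} and the condition $u(0)=0$ give
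$v_{x}=u$, so that $v\in\WO^{1,2}_{p}(Q)$ and $v_{t}=av_{xx}+F$.

Equation \eqref{div2} is \eqref{div} with $f=\Lambda^{-1}DF$.
Conversely, for $f\in L_{p}(Q)$ the function
$z=\Lambda Gf\in\cHO^{1}_{p}(Q)$ satisfies $z_{t}=z_{xx}+\Lambda f$ and
$\|z\|_{p}+\|z_{x}\|_{p}\leq N\|f\|_{p}$. A function $u$ solves
\eqref{div} if and only if $u-z$ solves \eqref{div2} with
$F=(a-1)z_{x}$.

Thus, for given $a$ and $p$, solvability for all right-hand sides holds
or fails for \eqref{eq} and \eqref{div} simultaneously, and the same is
true for uniqueness. Theorem \ref{thm div} now follows from Corollary
\ref{cor} and \eqref{est}. \qed

\section{Proof of Theorem \ref{thm multi}}\label{sec multi}

By the method of continuity it suffices to prove \eqref{multi} for
smooth $u$ vanishing for small $t$ and for large $|x|$. After extending
the $a^{ij}$ periodically in $t$ and mollifying them, we may assume
that they are smooth on $\bR^{2}$ with bounded derivatives of all
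orders. The constants below do not depend on these derivatives. In this
section $Du$ is the gradient in $x$.

For $z=(t,x)$ let $C_{r}(z)=(t-r^{2},t+r^{2})\times B_{r}(x)$ and
$C^{-}_{r}(z)=(t-r^{2},t)\times B_{r}(x)$. The $C_{r}(z)$ are the balls
of the parabolic metric. Cylinders whose centers are not shown are
concentric. We use three known results.

(a) (Kim and Krylov \cite{KK}) The operator $\cL$ is an isomorphism of
$\WO^{1,2}_{2}(Q^{d})$ onto $L_{2}(Q^{d})$, and the norm of its inverse
is at most $N(d,\delta)$. By the standard localization this implies
that, if $\cL v=0$ in $C_{2r}$, then
$\|Dv\|_{L_{2}(C_{r})}\leq Nr^{-1}\|v\|_{L_{2}(C_{2r})}$.

(b) (The local maximum principle, see Chapter VII of \cite{Li}) If $v$
is smooth and $\cL v=0$ in $C_{r}(z)$, then
$|v(z)|\leq N(d,\delta)r^{-d-2}\|v\|_{L_{1}(C^{-}_{r}(z))}$.

(c) (Shen \cite{Sh}; for doubling metric spaces, which we need here,
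see \cite{AC}) Let $T$ be a bounded linear operator in
$L_{2}(\bR^{d+1})$ and let $q\in(2,\infty)$. Assume that for any
cylinder $C_{r}$ and any $f\in L_{2}$ vanishing in $C_{3r}$
\begin{equation}\label{rh}
\|Tf\|_{L_{q}(C_{r})}\leq
N_{0}r^{(d+2)(1/q-1/2)}\|Tf\|_{L_{2}(C_{2r})}.
\end{equation}
Then $T$ is bounded in $L_{p}$ for $2<p<q$, with a bound depending only
on $d,p,q,N_{0}$, and the norm of $T$ in $L_{2}$.

The one-dimensional theory enters the estimate of the derivatives in
$x'$ through the following lemma.

\begin{lemma}\label{lem ring}
Let $s\in(p_{-},2)$ and $f\in C^{\infty}_{0}(C_{r})$. Let $u$ be the
bounded solution of $\cL u=f$ in $\bR^{d+1}$ that vanishes for large
negative $t$. Then, with $\Gamma=C_{2r}\setminus C_{3r/2}$,
$$
r^{-2}\|u\|_{L_{2}(\Gamma)}+r^{-1}\|Du\|_{L_{2}(\Gamma)}
\leq N(d,\delta,\kappa,s)\,r^{(d+2)(1/2-1/s)}\|f\|_{L_{s}(C_{r})}.
$$
\end{lemma}

\begin{proof}
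By translation and parabolic dilation we may assume that
$C_{r}=C_{1}(0)$. For $z\in\Gamma$ we have
$C_{1/2}(z)\subset C_{3}\setminus C_{1}$, and $\cL u=0$ there. By (a)
and (b) the left-hand side is at most $N\|u\|_{L_{1}(C_{3})}$.

Take $F\in C^{\infty}_{0}(C_{1})$ with $F\geq|f|$ and
$\|F\|_{L_{s}}\leq2\|f\|_{L_{s}}$, and let $U$ be the corresponding
solution. By the maximum principle $|u|\leq U$. The function $U$
vanishes for $t\leq-1$. On bounded time intervals it decays, with its
derivatives, faster than any power of $|x|$. Hence the integrals
$\bar U$, $\bar F$ of $U$, $F$ with respect to $x'$ satisfy
$$
\bar U_{t}=a^{11}D_{11}\bar U+\bar F.
$$
By Theorem \ref{thm solv}, rescaled to the time interval $(-1,9)$, and
by H\"older's inequality,
$$
\|u\|_{L_{1}(C_{3})}\leq N\|\bar U\|_{L_{s}((-1,9)\times\bR)}
\leq N\|\bar F\|_{L_{s}(\bR^{2})}\leq N\|f\|_{L_{s}(C_{1})},
$$
as required.
\end{proof}

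\begin{lemma}\label{lem tang}
Let $p>p_{-}$ and $l,m\geq2$. If $u\in\WO^{1,2}_{2}(Q^{d})$ and
$\cL u\in L_{p}(Q^{d})$, then
$$
\|D_{lm}u\|_{L_{p}(Q^{d})}\leq
N(d,\delta,\kappa,p)\|\cL u\|_{L_{p}(Q^{d})}.
$$
\end{lemma}

\begin{proof}
For $f\in L_{2}(\bR^{d+1})$ let $u$ be the solution of
$\cL u=fI_{Q^{d}}$ which vanishes for $t\leq0$ and is of class
$W^{1,2}_{2}$ on bounded time intervals. Put $Tf=I_{Q^{d}}D_{lm}u$. By
(a) the operator $T$ is bounded in $L_{2}$. We have to show that it is
bounded in $L_{p}$.

Suppose that $f=0$ in $C_{3r}$. Since the coefficients are independent
of $x'$, the function $v=D_{lm}u$ is a smooth solution of $\cL v=0$ in
$C_{3r}$. If $z\in C_{r}\cap Q^{d}$, then $C_{r}(z)\subset C_{2r}$ and
$v=Tf$ in $C^{-}_{r}(z)$. So (b) yields \eqref{rh} for every $q$, and
(c) settles the case $p>2$.

Now let $p_{-}<s<p<2$ and $q=s/(s-1)$. By (c) and duality it suffices
to check \eqref{rh} for $T^{*}$. Let $w=T^{*}g$, where $g\in L_{2}$
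vanishes in $C_{3r}$. Note that $w=0$ outside $Q^{d}$. Take
$f\in C^{\infty}_{0}(C_{r}\cap Q^{d})$ and the corresponding $u$. Take
also $\chi\in C^{\infty}_{0}(C_{2r})$ such that $\chi=1$ in $C_{3r/2}$,
$|D\chi|\leq Nr^{-1}$, and $|\cL\chi|\leq Nr^{-2}$. By uniqueness in
(a) we have $T\cL(\chi u)=I_{Q^{d}}D_{lm}(\chi u)$, and this function
vanishes outside $C_{2r}$. Hence
$$
0=\int w\,\cL(\chi u)\,dxdt=\int wf\,dxdt+
\int_{\Gamma}w\,(u\cL\chi-2a^{ij}D_{i}\chi D_{j}u)\,dxdt.
$$
By Lemma \ref{lem ring} and the equality $1/2-1/s=1/q-1/2$,
$$
\Big|\int wf\,dxdt\Big|\leq
Nr^{(d+2)(1/q-1/2)}\|w\|_{L_{2}(C_{2r})}\|f\|_{L_{s}(C_{r})}.
$$
Taking the supremum over $f$ gives \eqref{rh} for $T^{*}$.
\end{proof}

To finish the proof of Theorem \ref{thm multi}, we apply Theorem
\ref{thm solv} to $u(\cdot,\cdot,x')$, raise the estimate to the power
$p$, and integrate in $x'$. Together with Lemma \ref{lem tang} this
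gives
$$
\|u_{t}\|+\|D_{11}u\|+\sum_{l,m\geq2}\|D_{lm}u\|
\leq N\|\cL u\|+N\sum_{l\geq2}\|D_{1l}u\|,
$$
where the norms are those of $L_{p}(Q^{d})$. By the
Calder\'on--Zygmund inequality in the variables $(x^{1},x^{l})$ and a
dilation of $x^{1}$,
$$
\|D_{1l}u\|\leq\varepsilon\|D_{11}u\|+N\varepsilon^{-1}\|D_{ll}u\|
$$
for any $\varepsilon>0$. We choose $\varepsilon$ small and use Lemma
\ref{lem tang} once more to get
$\|u_{t}\|+\|D^{2}u\|\leq N\|\cL u\|$. Since $\|u\|\leq\|u_{t}\|$ and
$\|Du\|\leq N(\|u\|+\|D^{2}u\|)$, estimate \eqref{multi} follows. \qed

\end{document}
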